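\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
\textbf{\LARGE Jarn\'ik's Problem for Systems of Linear Forms: Small Divisors and the Ratio of Diophantine Exponents}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Jarn\'ik's problem asks for the least possible ratio of the ordinary and uniform Diophantine exponents of a real $n\times m$ matrix. Marnat and Moshchevitin solved it for a single row and for a single column.

We solve it for totally irrational matrices of every size and for every finite value $w$ of the ordinary exponent, up to a factor depending only on $m$. The least value of $\omega/\hat\omega-1$ has the order of
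\[
\min(1,nw-m)\,\min(w^{2m-1},w^{1/m})\prod_{i=1}^{m-1}\operatorname{dist}\bigl(i/w,\mathbb Z_{>0}\bigr).
\]
Thus the joint spectrum meets the diagonal at finitely many rational points, and its order of contact at the Dirichlet point is $\gcd(m,n)$. We obtain asymptotically exact formulas as $w\to0$, and at the Dirichlet point when $m$ divides $n$. For $m\times m$ matrices the sharp inequality is $\omega-\hat\omega\geq(m!+o(1))(\omega-1)^m$ as $\omega\to1$. The proofs combine an explicit recursive inequality with a nested construction of templates.
\end{abstract}

\section{Introduction}

Fix integers $m,n\geq1$ and put $d=m+n$. A matrix $\xi\in\mathbb R^{n\times m}$ assigns to each vector $z=(x,y)\in\mathbb R^m\oplus\mathbb R^n$ a height and an error,
\[
X(z):=\|x\|_2,\qquad L(z):=\|\xi x-y\|_2 .
\]
Let $\mathcal L_\xi$ be the subspace on which the error vanishes. As in \cite{MMS,Lavrov}, we call $\xi$ totally irrational when
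\begin{gather}
\mathcal L_\xi\ \text{contains no nonzero integer vector},\label{cond1}\\
\mathcal L_\xi\ \text{lies in no rational hyperplane}.\label{cond2}
\end{gather}
If $X_1<X_2<\cdots$ and $L_1>L_2>\cdots$ are the heights and errors of the best approximations, then the ordinary and uniform exponents are
\begin{equation}\label{eq:exponents}
\omega(\xi)=\limsup_{i\to\infty}\frac{-\log L_i}{\log X_i},\qquad
\hat\omega(\xi)=\liminf_{i\to\infty}\frac{-\log L_i}{\log X_{i+1}} .
\end{equation}
They satisfy $\omega\geq\hat\omega\geq m/n$.

Lavrov \cite{Lavrov}, answering questions from \cite{MMS}, found the spectrum of each exponent when the ratios $L_i/L_{i+1}$ are bounded. He leaves aside the joint spectrum of the two. For general $m$ and $n$ its boundary is unknown even when no condition is put on the ratios. For $m/n\leq w<\infty$ define
\[
G_{m,n}(w):=\inf\Bigl\{\frac{\omega(\xi)}{\hat\omega(\xi)}:\ \xi\in\mathbb R^{n\times m}\ \text{totally irrational},\ \omega(\xi)=w\Bigr\}.
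\]

\noindent\textbf{Problem 1} (Jarn\'ik's problem): Find the best possible inequality between $\omega$ and $\hat\omega$, that is, determine $G_{m,n}$.

Jarn\'ik \cite{Jarnik} proved that $\omega/\hat\omega\geq\hat\omega-1$ for $m=2$, and that $\omega/\hat\omega\geq\hat\omega^{1/(m-1)}-3$ for $m\geq3$ and $\hat\omega>(5m^2)^{m-1}$. Laurent \cite{Laurent} showed that Jarn\'ik's inequalities for $d=3$ are optimal. For $\min(m,n)=1$, Schmidt and Summerer \cite{SS3} conjectured that their regular graph is extremal, and Marnat and Moshchevitin \cite{MM} proved this. For $m=2$ and $\hat\omega>1$, Moshchevitin \cite{Mo} improved Jarn\'ik's bound. See \cite{German} for a survey. When $m,n\geq2$ and $(m,n)\neq(2,2)$, we know of no earlier general improvement of $\omega\geq\hat\omega$ near the Dirichlet value $m/n$. The first case is raised in \cite[Remark~3]{Mo}.

\noindent\textbf{Problem 2:} For $m=2$ and $n\geq3$, can the bound $\omega\geq\hat\omega$ be improved in the range $2/n<\hat\omega<1$?

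We solve Problem~1 for all $m$, $n$ and $w$ up to a factor in $G_{m,n}-1$ that depends only on $m$, and with the exact constant in two limiting regimes. For totally irrational matrices we answer Problem~2 and its analogue in every dimension. Our main tool for lower bounds is the following inequality. We write $x^+=\max(x,0)$, and $\{x\}$ is the fractional part of $x$.

\begin{theorem}[Recursive inequality]\label{th:recursive}
Let $\xi$ be totally irrational with $\omega(\xi)<\infty$. Put $a=1/\omega(\xi)$ and assume that $ia\notin\mathbb Z$ for $1\leq i<m$. Define
\[
K(Q)=\sum_{r\geq0}\bigl(1-(1+a-aQ)Q^r\bigr)^+\qquad(1\leq Q<1+1/a),
\]
and $K(Q)=\infty$ for $1+1/a\leq Q\leq\infty$. Starting from $M_0=0$ and $Q_0=\omega(\xi)/\hat\omega(\xi)$, put
\begin{equation}\label{eq:recursion}
\begin{aligned}
M_i&=M_{i-1}+K(Q_{i-1})&&(1\leq i\leq m),\\
Q_i&=Q_{i-1}\,\frac{1+M_i/\{ia\}}{1-M_i/(1-\{ia\})}&&(1\leq i<m),
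\end{aligned}
\end{equation}
with $Q_i=\infty$ if $M_i\geq1-\{ia\}$. Then $M_m\geq n-ma$.
\end{theorem}

For $m=1$ this gives the sharp inequality of Marnat and Moshchevitin for simultaneous approximation. Each further variable brings in one small divisor. Our main theorem shows that all these divisors really occur. Let $\langle x\rangle$ be the distance from $x$ to the nearest \emph{positive} integer, and set
\[
\Delta_{m,n}(w):=\min(1,nw-m)\,\min(w^{2m-1},w^{1/m})\prod_{i=1}^{m-1}\Bigl\langle\frac iw\Bigr\rangle .
\]

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that for all $m,n\geq1$ and all $w\in[m/n,\infty)$
\[
C^{-m}\Delta_{m,n}(w)\leq G_{m,n}(w)-1\leq C^{m}\Delta_{m,n}(w).
\]
\end{theorem}

\begin{corollary}\label{cor:diagonal}
Let $m/n\leq w_0<\infty$. A totally irrational $n\times m$ matrix with $\omega=\hat\omega=w_0$ exists if and only if $w_0=m/n$, or $w_0$ is a reduced fraction $u/v$ with $u<m$. At such a point
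\[
G_{m,n}(w)-1\asymp|w-w_0|^N\quad(w\to w_0),\qquad
N=\begin{cases}\gcd(m,n),&w_0=m/n,\\ \lfloor(m-1)/u\rfloor,&w_0>m/n.\end{cases}
\]
\end{corollary}

So the answer to Problem~2 is yes, except at the points $1/2,1/3,\dots$ of the range.

For small exponents the order of magnitude can be replaced by an asymptotic formula, uniform in $n$. We use the function
\[
\Lambda(t):=\frac1t\log\frac1{1-t}-1=\frac t2+\frac{t^2}3+\cdots\qquad(0\leq t<1).
\]

\begin{theorem}\label{th:small}
Let $m/n\leq w\leq1$, and define $\vartheta\in[0,1)$ by $\Lambda(\vartheta)=nw-m$. Then
\[
G_{m,n}(w)-1=e^{O(mw)}\,\vartheta w\prod_{i=1}^{m-1}2w^2\Bigl\{\frac iw\Bigr\}\Bigl(1-\Bigl\{\frac iw\Bigr\}\Bigr),
\]
with an absolute implied constant. Moreover, $G_{m,n}(w)-1\leq2^{1-m}$.
\end{theorem}

The regular graph gives a ratio that tends to $(1+w)^{1/m}$ as $n\to\infty$; see \eqref{eq:regular}. Hence the matrix analogue of the Schmidt--Summerer conjecture fails, by a factor exponential in $m$.

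Our last theorem gives the exact constant at the Dirichlet point when $m$ divides $n$.

\begin{theorem}\label{th:square}
Fix integers $m,k\geq1$. As $w$ decreases to $1/k$,
\[
G_{m,km}(w)-1\sim m!\,\Bigl(\frac{2(kw-1)}{k+1}\Bigr)^m .
\]
In particular, totally irrational $m\times m$ matrices satisfy $\omega-\hat\omega\geq(m!+o(1))(\omega-1)^m$ as $\omega\to1$, and the constant $m!$ is best possible.
\end{theorem}

For $m=n=2$ the lower bound agrees with that of \cite{Mo}.\footnote{The bound in \cite{Mo} is $\omega/\hat\omega\geq g$, where $g$ is the largest root of $\alpha g=\max(\alpha-1,1)+\alpha(\alpha-1)/(g-\alpha+1)$ and $\alpha=\hat\omega$. In the arXiv text the closed form of this root for $\alpha\leq2$ has $4\alpha^2(\alpha-1)$ under the radical, where the equation gives $4\alpha(\alpha-1)^2$.}

We work in the parametric geometry of numbers of Schmidt and Summerer \cite{SS} and Roy \cite{Roy}, extended to matrices by Das, Fishman, Simmons and Urba\'nski \cite{DFSU}. Following a rising line in Section~\ref{sec:recursive} corresponds to following the growing span of consecutive best approximations, as Nguyen, Po\"els and Roy \cite{NPR} do for $m=1$. Our monotone quantities play the part of Moshchevitin's monotonicity lemma \cite[Lemma~3]{Mo} and of Lavrov's block lemma \cite{Lavrov}. Templates whose first components stay together for a long time appear in \cite{DFSU,MMS}. The new steps are an induction in which the time scales multiply, and a construction that inserts a whole system in place of one component of a regular graph.

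\section{General theory}

\subsection{Templates}

For $s\geq0$, let $\exp(-\eta^\xi_j(s))$ be the $j$th successive minimum of $\mathbb Z^d$ for the norm $\max(e^{-s}X(z),L(z))$. A \emph{template} is a continuous map $\eta:[0,\infty)\to\mathbb R^d$, with finitely many linear pieces on each bounded interval, such that
\begin{enumerate}
\item[(T1)] $\eta_1\geq\dots\geq\eta_d$, and $0\leq\eta_j'\leq1$ for all $j$;
\item[(T2)] $\eta_1(s)+\dots+\eta_d(s)=ms$;
\item[(T3)] on every interval where $\eta_k>\eta_{k+1}$, the sum $\eta_1+\dots+\eta_k$ is concave and has integer slopes.
\end{enumerate}
Derivatives are always taken from the right. After a linear change of variables these are the balanced templates of \cite{DFSU}. The only deep result that we use is the following.

\begin{theorem}[{\cite[Theorem~4.2]{DFSU}}]\label{th:DFSU}
For every $\xi\in\mathbb R^{n\times m}$ there is a template $\eta$ such that $\eta-\eta^\xi$ is bounded. For every template $\eta$ there is a matrix $\xi$ with the same property.
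\end{theorem}

\begin{lemma}\label{lem:dictionary}
Let $\eta-\eta^\xi$ be bounded. If \eqref{cond1} fails, then $\eta_1(s)/s\to1$. If it holds, then
\[
\limsup_{s\to\infty}\frac{\eta_1(s)}s=\frac{\omega}{1+\omega},\qquad
\liminf_{s\to\infty}\frac{\eta_1(s)}s=\frac{\hat\omega}{1+\hat\omega}.
\]
Condition \eqref{cond2} holds if and only if $\eta_d(s)\to\infty$.
\end{lemma}
\begin{proof}
We have $\eta_1^\xi(s)=\max_{z\neq0}\min(s-\log X(z),-\log L(z))$, which gives the first claim. Under \eqref{cond1} this function equals $-\log L_i$ on $[\log(X_i/L_i),\log(X_{i+1}/L_i)]$ for large $i$, and has slope $1$ between these intervals. Now apply \eqref{eq:exponents}.

By Mahler's theorem on polar bodies,
\[
e^{\eta_d^\xi(s)}\asymp\min_{0\neq(u,v)\in\mathbb Z^m\oplus\mathbb Z^n}\max\bigl(e^s\|u+\xi^{\top}v\|_2,\|v\|_2\bigr).
\]
The right side is nondecreasing. It is bounded exactly when some nonzero integer vector $(u,v)$ satisfies $u+\xi^\top v=0$, that is, is orthogonal to $\mathcal L_\xi$.
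\end{proof}

\subsection{Rising and falling lines}

Given $w\geq m/n$, we use throughout the notation
\[
a=\frac1w,\quad D=1+a,\quad j_i=\lfloor iD\rfloor+1,\quad \rho_i=j_i-iD=1-\{ia\},\quad \nu_i=\rho_i(1-\rho_i).
\]
Since $d-mD=n-ma\geq0$, we have $1=j_0<j_1<\dots<j_{m-1}<d$. For a template $\eta$ put
\[
f_j(s)=s-D\eta_j(s),\qquad F_k=f_1+\dots+f_k,\qquad h_k=\eta_1'+\dots+\eta_k' .
\]
Then $f_1\leq\dots\leq f_d$ and $0=h_0\leq h_1\leq\dots\leq h_d=m$. Also
\begin{equation}\label{eq:slopes}
-a\leq f_j'\leq1,\qquad F_k'=k-Dh_k,\qquad F_d(s)=(n-ma)s .
\end{equation}
Let $g\geq1$ and $\hat w=w/g$. The inequalities $\hat w/(1+\hat w)\leq\eta_1(s)/s\leq w/(1+w)$ are equivalent to
\begin{equation}\label{eq:strip}
f_1(s)\geq0,\qquad s+f_1(s)/a\leq g\,(s-f_1(s)).
\end{equation}

Define the \emph{rank} and the \emph{index} of a point $(s,v)$ by
\[
k(s,v)=\#\{j:f_j(s)<v\},\qquad h(s,v)=h_{k(s,v)}(s).
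\]
By (T3) the index is an integer. It is at most the rank, and
\begin{equation}\label{eq:compare}
f_j(s)<v\ \Longrightarrow\ h_j(s)\leq h(s,v),\qquad
f_j(s)\geq v\ \Longrightarrow\ h_{j-1}(s)\geq h(s,v).
\end{equation}
We study these numbers on the \emph{falling lines} $v=a(q-s)$ and the \emph{rising lines} $v=s-p$.

\begin{lemma}\label{lem:lines}
Along a falling line, the rank and the index are right-continuous nonincreasing functions of $s$. If $f_1(p)\geq0$, then for $s\geq p$
\begin{equation}\label{eq:area}
\sum_{j=1}^d\bigl(s-p-f_j(s)\bigr)^+=D\int_p^sh(t,t-p)\,dt .
\end{equation}
\end{lemma}
\begin{proof}
Each $f_j(s)+as$ is continuous and nondecreasing. This proves the claim for the rank, and right-continuity of the index follows. While the rank has a constant value $k$, the function $h_k$ is nonincreasing by (T3). Suppose that the rank drops from $k$ to $k'$ at time $s$. Then $k'=0$ or $f_{k'}<f_{k'+1}$ near $s$. In both cases $h_{k'}(s)\leq h_{k'}(s-0)\leq h_k(s-0)$.

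Both sides of \eqref{eq:area} vanish at $s=p$. Outside a discrete set, the left side has derivative $k-F_k'=Dh_k$, where $k=k(s,s-p)$.
\end{proof}

\subsection{Arch systems}

An \emph{arch system} on an interval is a finite family of continuous nonnegative functions with the following two properties. Their sum is affine. Each member is concave, with slopes in $\{1,-a\}$, on every interval where it is positive. A \emph{gap} is an open interval on which all members are positive.

\begin{lemma}\label{lem:realization}
Suppose that an arch system on $[0,\infty)$ has $d$ members with sum $(n-ma)s$, that each member has arbitrarily large zeros, and that every gap $(p,q)$ satisfies $q\leq gp$, where $g\geq1$. Then some totally irrational $\xi$ has $\omega(\xi)=w$ and $\hat\omega(\xi)\geq w/g$. In particular, $G_{m,n}(w)\leq g$.
\end{lemma}
\begin{proof}
Let $f_1\leq\dots\leq f_d$ be the members in increasing order, and let $F_k$ be their partial sums. The difference quotients of each $f_j$ lie in $[-a,1]$. Suppose that $f_k<f_{k+1}$ on an interval. There the upper $d-k$ functions form a fixed subfamily of positive members. Hence $F_k$ is convex there, with at most $d$ corners and with slopes in $k-D\mathbb Z$. So the functions $(s-f_j)/D$ satisfy (T1)--(T3), but their corners may accumulate.

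To remove this defect, put $F_k^*=F_k+k(d-k)$ for $0\leq k\leq d$. For each $s$ let $k\mapsto\tilde F_k(s)$ be the greatest convex minorant of $k\mapsto F_k^*(s)$. Then $F_k\leq\tilde F_k\leq F_k^*$, so $\tilde F_0=0$ and $\tilde F_d=F_d$. The functions
\[
\tilde f_k=\tilde F_k-\tilde F_{k-1}=\max_{i<k}\,\min_{j\geq k}\frac{F_j^*-F_i^*}{j-i}
\]
are nondecreasing in $k$, differ boundedly from $f_k$, and have difference quotients in $[-a,1]$. If $\tilde f_k(s)<\tilde f_{k+1}(s)$, then $\tilde F_k=F_k^*$ and $F_{k+1}^*-2F_k^*+F_{k-1}^*>0$ at $s$. The last inequality says that $f_{k+1}(s)-f_k(s)>2$. Thus (T3) is inherited. Moreover, near any $s_0$ the minorant is determined by $F_0^*$, $F_d^*$ and those $F_k^*$ for which $f_{k+1}(s_0)-f_k(s_0)>1$. These have finitely many linear pieces near $s_0$. Therefore $\eta_j=(s-\tilde f_j)/D$ is a template.

On a maximal gap $(p,q)$ we have $f_1(s)\leq\min(s-p,a(q-s))$. Hence $f_1$ satisfies \eqref{eq:strip}. It also has arbitrarily large zeros. If a member $\phi$ vanishes at $p$, then $s-\phi(s)\geq p$ for $s\geq p$. So $\eta_d\to\infty$. Theorem~\ref{th:DFSU} and Lemma~\ref{lem:dictionary} now give the matrix.
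\end{proof}

The simplest example is the regular graph of \cite{SS3}, written for general $m$ and $n$. For $w>m/n$ choose $g>1$ with
\begin{equation}\label{eq:regular}
g^m-1=w(1-g^{-n}).
\end{equation}
For each $r\in\mathbb Z$ take an arch that rises from $0$ on $[g^r,g^{r+n}]$ and falls on $[g^{r+n},g^{r+d}]$. By \eqref{eq:regular} it ends at height $0$. Join the arches whose indices are congruent modulo $d$. At each time $n$ members rise and $m$ fall, so Lemma~\ref{lem:realization} gives
\begin{equation}\label{eq:regular bound}
G_{m,n}(w)\leq(1+w)^{1/m}.
\end{equation}

\subsection{The nested construction}

A \emph{run} of size $j$, drift $\rho\in(0,1]$ and mesh $\gamma$ is an arch system on $[0,1]$ with $j$ members, such that the sum is $\rho s$, all gaps have length at most $\gamma$, and one member equals $s-1+\rho$ on $[1-\rho,1]$. We call this member \emph{outgoing}. All members vanish at $0$, and all except the outgoing one vanish at $1$.

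\begin{lemma}\label{lem:nest}
Suppose that there is a run of size $j$, drift $\rho$ and mesh $\gamma$. Let $N\geq1$ be an integer with $\rho':=\rho+N-D>0$, and define $\lambda>1$ by
\begin{equation}\label{eq:lambda}
\sum_{r=1}^{N-1}\lambda^{-r}+\rho\lambda^{-N}=a .
\end{equation}
\begin{enumerate}
\item[(i)] There is an arch system on $[0,\infty)$ with $j+N$ members and sum $\rho's$, in which each member has arbitrarily large zeros and every gap $(p,q)$ has $q/p\leq1+\gamma(\lambda-1)$.
\item[(ii)] If $\rho'<1$, there is a run of size $j+N$, drift $\rho'$ and mesh $\mu\gamma$, where
\begin{equation}\label{eq:mu}
\mu=(1-\lambda^{-1})\min\bigl(1,(1-\rho')\lambda^N\bigr).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The left side of \eqref{eq:lambda} decreases from $a+\rho'$ to $0$ on $[1,\infty)$, so $\lambda$ is well defined.

(i) For $r\in\mathbb Z$ put $s_r=\lambda^r$ and $\ell_r=s_{r+1}-s_r$. On the cell $[s_r,s_{r+1}]$ place a copy of the run, scaled by $\ell_r$ in both coordinates. Let the outgoing member of this copy keep slope $1$ until time $s_{r+N}$. By \eqref{eq:lambda} its height is then
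\[
\rho\ell_r+\ell_{r+1}+\dots+\ell_{r+N-1}=a\ell_{r+N}.
\]
Let it fall with slope $-a$ on the next cell. It reaches $0$ at $s_{r+N+1}$. At that time $j-1$ members of the copy that has just ended also vanish, and these $j$ functions start the next copy.

On each cell we have one copy of the run, $N-1$ further rising members and one further falling member. The sum therefore has slope $\rho+N-1-a=\rho'$. All members tend to $0$ as $s\to0$, and each one returns to $0$ at arbitrarily large times. A gap lies in a single cell $[s_r,s_{r+1}]$ and has length at most $\gamma\ell_r=\gamma(\lambda-1)s_r$.

(ii) Keep this system on $[0,1]$. At time $s_0=1$ there are $j$ members at height $0$ and $N$ rising members, which come from the cells $-N,\dots,-1$. The one from cell $-N$ equals $s-\sigma$ on $[\sigma,1]$ for some $\sigma\geq\lambda^{-N}$. From now on let it keep slope $1$. If $N=1$, stop and put $T=1$.

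If $N\geq2$, continue the construction with the other members and with $N-1$ in place of $N$. Thus for $r\geq0$ the member from cell $r-N+1$ falls on cell $r$, and the length of that cell is now defined by
\[
a\ell_r=\rho\ell_{r-N+1}+\ell_{r-N+2}+\dots+\ell_{r-1}.
\]
The coefficients on the right have sum $\rho+N-2=a-(1-\rho')<a$. Hence $\ell_r\leq\ell_{-1}$ for all $r$, and $\ell_r\to0$ geometrically. The cells accumulate at a finite time $T>1$, and all members except $s-\sigma$ tend to $0$ there. The sum still has slope $\rho'$.

In both cases $T-\sigma=\rho'T$, so $T\geq\max(1,\lambda^{-N}/(1-\rho'))$. All gaps have length at most $\gamma\ell_{-1}=\gamma(1-\lambda^{-1})$. Scaling by $1/T$ gives the required run.
\end{proof}

\begin{lemma}\label{lem:lambda}
The root of \eqref{eq:lambda} satisfies
\begin{gather}
\rho'=\sum_{r=1}^{N-1}(1-\lambda^{-r})+\rho(1-\lambda^{-N}),\label{eq:drift}\\
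\lambda<1+w,\qquad \Lambda(a\log\lambda)\leq w\rho',\qquad \log\lambda\leq2w^2\rho' .\label{eq:lambda bounds}
\end{gather}
\end{lemma}
\begin{proof}
The identity restates \eqref{eq:lambda}. The first bound follows from $a<\sum_{r\geq1}\lambda^{-r}$. Next,
\[
a=\int_0^{a+\rho'}\lambda^{-\lceil v\rceil}\,dv\leq\frac{1-\lambda^{-a-\rho'}}{\log\lambda}.
\]
With $t=a\log\lambda$ this reads $e^{-t(1+w\rho')}\leq1-t$, which is the second bound. The third follows because $\Lambda(t)\geq t/2$.
\end{proof}

Assume now that $w>m/n$ and $ia\notin\mathbb Z$ for $1\leq i<m$. The single function $s$ is a run of size $j_0=1$, drift $\rho_0=1$ and mesh $1$. For $i=1,\dots,m-1$ apply Lemma~\ref{lem:nest}(ii) with $N_i=j_i-j_{i-1}$. Step $i$ produces a run of size $j_i$ and drift $\rho_i$. Finally apply Lemma~\ref{lem:nest}(i) with $N_m=d-j_{m-1}$, for which $\rho'=n-ma$. Denote by $\lambda_i$ and $\mu_i$ the numbers \eqref{eq:lambda} and \eqref{eq:mu} at step $i$.

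\begin{proposition}\label{pr:construction}
Under these assumptions, with $\Lambda(\vartheta)=nw-m$,
\[
G_{m,n}(w)-1\leq(\lambda_m-1)\prod_{i=1}^{m-1}\mu_i,\qquad \lambda_m-1\leq(1+w)w\vartheta .
\]
\end{proposition}
\begin{proof}
The first bound comes from Lemma~\ref{lem:realization}. The second follows from $\lambda-1\leq\lambda\log\lambda$ and \eqref{eq:lambda bounds}.
\end{proof}

The remaining values of $w$ are the zeros of $\Delta_{m,n}$.

\begin{lemma}\label{lem:zeros}
If $\Delta_{m,n}(w)=0$, then some totally irrational matrix has $\omega=\hat\omega=w$.
\end{lemma}
\begin{proof}
If $w=m/n$, take $\eta_j=ms/d$ for all $j$. Otherwise $j=iD$ is an integer for some $1\leq i<m$. Take
\[
\eta_1=\dots=\eta_j=\frac sD,\qquad \eta_{j+1}=\dots=\eta_d=\frac{(m-i)s}{d-j}.
\]
This is a template because $d-j\geq(m-i)D$. Apply Theorem~\ref{th:DFSU} and Lemma~\ref{lem:dictionary}.
\end{proof}

\section{Proof of Theorem \ref{th:recursive}}\label{sec:recursive}

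We first bound $K$. Put $t=a(Q-1)$ and assume $0<t<1$. The terms $(1-(1-t)Q^r)^+$ decrease with $r$. Comparing their sum with an integral gives
\begin{equation}\label{eq:K}
K(Q)\leq t+\frac{t\Lambda(t)}{\log Q}\leq t+(a+t)\Lambda(t)\leq(a+3)\Lambda(t).
\end{equation}
Here we used $\log Q\geq1-1/Q$ and $t\leq2\Lambda(t)$. In particular, $K$ is continuous in $(a,Q)$ wherever it is finite, including at $Q=1$.

Suppose that $M_m<n-ma$. Then all numbers in \eqref{eq:recursion} are finite and depend continuously on $a$ and $Q_0$. So the inequality persists if we take $a=1/w$ and $Q_0=g=w/\hat w$, where $w>\omega(\xi)$ and $\hat w<\hat\omega(\xi)$ are close enough to the exponents. We make this replacement. Then
\[
1<Q_i<D/a\quad(0\leq i<m),\qquad M_i<\rho_i<1\quad(1\leq i<m).
\]
Take a template for $\xi$. By Lemma~\ref{lem:dictionary}, \eqref{eq:strip} holds for all large $s$, and $s-f_d(s)\to\infty$.

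For $0\leq i<m$ define
\[
\tau_i(s)=s-\frac{F_{j_i}(s)}{\rho_i}.
\]
For large $s$, \eqref{eq:slopes} and $f_1\geq0$ give
\begin{equation}\label{eq:tau}
\tau_i(s)\leq s-f_{j_i}(s)\leq s,\qquad \tau_i'=\frac D{\rho_i}(h_{j_i}-i).
\end{equation}
We prove the following two statements by alternating induction.
\begin{enumerate}
\item[$(\uparrow_i)$] For all sufficiently large $p$,
\[
D\int_p^\infty\bigl(i-h(s,s-p)\bigr)^+ds\leq M_i\,p .
\]
\item[$(\downarrow_i)$] For all sufficiently large $s$ and all $q\geq s$,
\[
h(s,a(q-s))\leq i\ \Longrightarrow\ q\leq Q_i\tau_i(s).
\]
\end{enumerate}
Statement $(\uparrow_0)$ is trivial. Both steps use the following observation.

\begin{lemma}\label{lem:monotone}
Let $h(s,a(q-s))\leq i$ and $b\geq s$. If $f_{j_i}(b)<a(q-b)$, then $\tau_i(b)\leq\tau_i(s)$.
\end{lemma}
\begin{proof}
Since $f_{j_i}'\geq-a$, the function $f_{j_i}$ is below the falling line on all of $[s,b]$. By Lemma~\ref{lem:lines} the index on this part of the line is at most $i$. So $h_{j_i}\leq i$ by \eqref{eq:compare}, and $\tau_i'\leq0$ by \eqref{eq:tau}.
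\end{proof}

\subsection{The step along a falling line}

\begin{lemma}\label{lem:down}
Statement $(\downarrow_0)$ holds. For $1\leq i<m$, statements $(\downarrow_{i-1})$ and $(\uparrow_i)$ imply $(\downarrow_i)$.
\end{lemma}
\begin{proof}
Write $j=j_i$ and $\rho=\rho_i$. Suppose that $h(s,a(q-s))\leq i$. Let $b\in[s,q]$ be the first time at which $f_j(b)\geq a(q-b)$. By Lemma~\ref{lem:monotone} and continuity, $\tau_i(b)\leq\tau_i(s)$. If $i=0$, then \eqref{eq:strip} gives $q\leq b+f_1(b)/a\leq g\tau_0(b)$, as required.

Let $i\geq1$. Introduce
\[
u(t)=t+\frac{F_{j-1}(t)}{1-\rho},\qquad\text{so that}\qquad u'=\frac D{1-\rho}(i-h_{j-1}).
\]
We compare $u(b)$ with $\tau_i(b)$ by means of the rising line through $(b,f_j(b))$. Its starting point $p=b-f_j(b)$ is large when $s$ is. Put
\[
W=F_{j-1}(b)+(1-\rho)f_j(b)=iD(b-p)-\sum_{l=1}^d\bigl(b-p-f_l(b)\bigr)^+ .
\]
By \eqref{eq:area} and $(\uparrow_i)$ we have $W\leq M_ip$. Since $u(b)=p+W/(1-\rho)$ and $\tau_i(b)=p-W/\rho$, it follows that
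\begin{equation}\label{eq:u tau}
u(b)\leq\frac{1+M_i/(1-\rho)}{1-M_i/\rho}\,\tau_i(b)=\frac{Q_i}{Q_{i-1}}\,\tau_i(b).
\end{equation}

Let $c\in[b,q]$ be the first time at which the index on the falling line is at most $i-1$. It exists because the index is $0$ at time $q$. On $[b,c)$ the index equals $i$, and $f_j$ is on or above the line. By \eqref{eq:compare}, $h_{j-1}\geq i$ there. Hence $c\leq u(c)\leq u(b)$. Applying $(\downarrow_{i-1})$ at time $c$, and then \eqref{eq:u tau}, we obtain
\[
q\leq Q_{i-1}c\leq Q_{i-1}u(b)\leq Q_i\tau_i(b)\leq Q_i\tau_i(s).\qedhere
\]
\end{proof}

\subsection{The step along a rising line}

\begin{lemma}\label{lem:up}
For $0\leq i<m$, statements $(\uparrow_i)$ and $(\downarrow_i)$ imply $(\uparrow_{i+1})$.
\end{lemma}
\begin{proof}
Write $j=j_i$, $\tau=\tau_i$ and $Q=Q_i$. Fix a large $p$ and let
\[
E=\{s\geq p:h(s,s-p)\leq i\}.
\]
Since the index is an integer, it suffices to show that $D|E|\leq K(Q)p$. We scale both coordinates so that $p=1$. The falling line through $(s,s-1)$ reaches height $0$ at the time $q(s)$ given by
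\[
Ds=1+aq(s).
\]
By $(\downarrow_i)$ we have $q(s)\leq Q\tau(s)\leq Qs$ for $s\in E$. As $aQ<D$, the set $E$ is bounded. So it is a finite union of intervals, some of which may be points. It contains $1$.

\emph{Grouping the components.} Put $T=\max(1,\tau)$. If $s\in E$ and $\tau(s)>1$, then $f_j(s)<s-1$ by \eqref{eq:tau}. Hence $h_j(s)\leq i$ and $\tau'(s)\leq0$. Thus $T$ is nonincreasing on each component of $E$.

Call a component a record if $T$ is larger at its left endpoint than at the left endpoints of all earlier components. The first component is a record. Group each record with the components that follow it before the next record. Let $[b_r,c_r]$, $0\leq r\leq R$, be the closed convex hulls of these groups, in order. Put $q_r=q(c_r)$ and $q_{-1}=1$. Then $b_0=T(b_0)=1$, and
\begin{equation}\label{eq:group1}
q_r\leq QT(b_r).
\end{equation}
We claim also that
\begin{equation}\label{eq:group2}
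1\leq T(b_r)\leq\min(b_r,v_r),\qquad\text{where}\quad v_r:=b_r-a(q_{r-1}-b_r).
\end{equation}
This is clear for $r=0$. Let $r\geq1$, and let $s\in E$ belong to the previous group. Then $\tau(b_r)=T(b_r)>\tau(s)$. By Lemma~\ref{lem:monotone}, $f_j(b_r)\geq a(q(s)-b_r)$. Let $s\to c_{r-1}$ and use \eqref{eq:tau}. This proves \eqref{eq:group2}.

\emph{A potential.} Let $\psi(v)=Q^{-1}+\dots+Q^{-l}$ for $Q^l\leq v<Q^{l+1}$ and $l\geq0$, the empty sum being $0$. Since $Q\psi(Qv)-\psi(v)=1$, we have $\int_v^{Qv}\psi=v-1$ for $v\geq1$. Put
\[
\Psi(v)=\int_1^v\min(a,\psi).
\]
Then $0\leq\Psi'\leq a$ and $\Psi(Qv)-\Psi(v)\leq v-1$. We deduce from \eqref{eq:group1} and \eqref{eq:group2} that
\begin{equation}\label{eq:potential}
\Psi(q_r)-\Psi(q_{r-1})\leq v_r-1 .
\end{equation}
Indeed, if $b_r\leq q_{r-1}$, then $1\leq v_r\leq q_{r-1}$ and $q_r\leq Qv_r$. So the left side is at most $\Psi(Qv_r)-\Psi(v_r)$. If $b_r>q_{r-1}$, then $q_r\leq Qb_r$. So the left side is at most
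\[
\bigl(\Psi(Qb_r)-\Psi(b_r)\bigr)+\bigl(\Psi(b_r)-\Psi(q_{r-1})\bigr)\leq b_r-1+a(b_r-q_{r-1})=v_r-1 .
\]

Now $D(c_r-b_r)=a(q_r-q_{r-1})-(v_r-1)$. Summing over $r$ and using \eqref{eq:potential}, we get
\[
D|E|\leq a(q_R-1)-\Psi(q_R)\leq\int_1^\infty(a-\psi)^+
=\sum_{l\geq0}\bigl(aQ^l(Q-1)-(Q^l-1)\bigr)^+=K(Q).\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th:recursive}]
Lemmas~\ref{lem:down} and~\ref{lem:up} give $(\uparrow_m)$. Fix a large $p$, and choose $s$ with $s-f_d(s)>p$. The left side of \eqref{eq:area} then equals $d(s-p)-F_d(s)=mDs-dp$. Hence
\[
M_mp\geq mD(s-p)-(mDs-dp)=(n-ma)p .
\]
This contradicts our assumption.
\end{proof}

For $m=1$ and $g=\omega/\hat\omega$ the theorem says that $K(g)\geq n-a$. If $\sum_{r=1}^ng^{-r}>a$, then $1+a-ag\geq g^{-n}$, and so $K(g)\leq\sum_{r=1}^n(1-g^{-r})<n-a$. Therefore $\hat\omega+\hat\omega^2/\omega+\dots+\hat\omega^n/\omega^{n-1}\leq1$, which is the inequality of \cite{MM}.

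For general $m$ we shall use a linearized form of the theorem.

\begin{corollary}\label{cor:linear}
In Theorem~\ref{th:recursive} put $B_i=1-1/Q_i$ and $S_i=B_0+\dots+B_i$. Let $\beta,\kappa>0$ be such that $K(Q)\leq\kappa(1-1/Q)$ whenever $0\leq1-1/Q\leq\beta$. Put
\[
\Pi_i=B_0\prod_{l=1}^i\Bigl(2+\frac\kappa{\nu_l}\Bigr)\qquad(0\leq i<m).
\]
Then $S_0=\Pi_0$, and $\Pi_{i-1}\leq\beta$ implies $S_i\leq\Pi_i$. Moreover,
\begin{equation}\label{eq:linear}
\Pi_{m-1}\geq\min\Bigl(\beta,\frac{n-ma}\kappa\Bigr).
\end{equation}
\end{corollary}
\begin{proof}
If $Q_i$ is finite, then \eqref{eq:recursion} gives $Q_{i-1}/Q_i\geq1-M_i/\nu_i$. Hence $B_i\leq B_{i-1}+M_i/\nu_i$. This also holds if $Q_i=\infty$, because then $M_i\geq\rho_i\geq\nu_i$.

Suppose that $\Pi_{i-1}\leq\beta$. By induction $S_{i-1}\leq\Pi_{i-1}$, and so $M_i\leq\kappa S_{i-1}$. For $i<m$ this gives $S_i\leq(2+\kappa/\nu_i)S_{i-1}\leq\Pi_i$. For $i=m$ it gives $n-ma\leq\kappa\Pi_{m-1}$.
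\end{proof}

\section{Proof of Theorem \ref{th:main}}

Large exponents need a separate and simpler inequality, of the same kind as Jarn\'ik's.

\begin{lemma}\label{lem:large}
If $\xi$ is totally irrational and $\omega<\infty$, then $1+\omega\leq(2m+1)(\omega/\hat\omega)^m$.
\end{lemma}
\begin{proof}
Take $w>\omega$, $0<\hat w<\hat\omega$ and $g=w/\hat w$. For a template of $\xi$ put $\chi_j(s)=s-\eta_j(s)$. These functions are nondecreasing and have sum $ns$. For large $s$,
\begin{equation}\label{eq:chi}
s\leq(1+w)\chi_1(s)\leq gs .
\end{equation}
Since $\eta_d\to\infty$, there is a large $s_*$ with $\eta_d'(s_*)>0$. Put $x=\chi_d(s_*)$ and $q=(1+w)x$. Then $s_*\leq dx/n\leq(m+1)x$.

Let $k$ and $h$ be the rank and the index on the line $v=a(q-s)$ for $s_*\leq s\leq q$. Note that $f_j$ is below this line exactly when $\chi_j<x$. At time $s_*$ we have $h\leq h_{d-1}<m$. So $h\leq m-1$ throughout. The function $\sum_{j\leq h+1}(x-\chi_j)^+$ is nonincreasing and at most $mx$. Where $k>h$, its derivative is $h_{h+1}-(h+1)\leq-1$. Hence the total time with $k>h$ is at most $mx$.

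For $0\leq i<m$ let $t_i\geq s_*$ be the first time with $h\leq i$, and put $t_{-1}=q$. On $[t_i,t_{i-1})$ we have $k>i$ during an initial period of some length $e_i$, and $k=h=i$ afterwards. If $i\geq1$, then $\chi_1$ is constant during the second period. If $i=0$, then $\chi_1(t_0+e_0)\geq x$. In both cases \eqref{eq:chi} gives $t_{i-1}\leq g(t_i+e_i)$. Since $t_{m-1}=s_*$,
\[
(1+w)x\leq g^m\Bigl(s_*+\sum_ie_i\Bigr)\leq(2m+1)g^mx .
\]
Let $w\to\omega$ and $\hat w\to\hat\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $G=G_{m,n}(w)$. By Lemma~\ref{lem:zeros} we may assume that $\Delta_{m,n}(w)>0$. We shall use the estimates
\begin{equation}\label{eq:elementary}
\tfrac12\min(1,ia)\langle ia\rangle\leq\nu_i\leq\langle ia\rangle,\qquad
\tfrac23\leq\frac{\vartheta}{\min(1,nw-m)}\leq2 .
\end{equation}
The second follows from $t/2\leq\Lambda(t)\leq t/(2-2t)$.

Let $B=1-1/Q\leq1/(2a+1)$. Then $t=aB/(1-B)\leq(a+\frac12)B\leq\frac12$, so $\Lambda(t)\leq t$. By \eqref{eq:K}, Corollary~\ref{cor:linear} applies with
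\[
\beta=\frac1{2a+1},\qquad\kappa=(a+3)\bigl(a+\tfrac12\bigr).
\]
Put $A=\max(1,a)$. Then $\kappa\leq6A^2$, and $2+\kappa/\nu_i\leq7A^2/\nu_i$ because $\nu_i\leq1/4$. Since $B_0\leq Q_0-1$, inequality \eqref{eq:linear} gives
\begin{equation}\label{eq:lower}
G-1\geq\frac{a}{(7A^2)^m}\min(1,nw-m)\prod_{i=1}^{m-1}\nu_i .
\end{equation}
There are three ranges of $w$.

\begin{enumerate}
\item $w\leq1$. Here $A=a$, and the lower bound follows from \eqref{eq:lower} and \eqref{eq:elementary}. For $i<m$ we have $N_i<a+2\leq3a$. So \eqref{eq:mu} and \eqref{eq:lambda bounds} give
\begin{equation}\label{eq:mu small}
\mu_i\leq(1-\rho_i)\lambda_i^{N_i}\log\lambda_i\leq2w^2\nu_i\,e^{6w}.
\end{equation}
The upper bound follows from Proposition~\ref{pr:construction} and \eqref{eq:elementary}.

\item $1<w\leq4m+1$. Here $A=1$, $a\geq1/(5m)$ and $1\leq w^{1/m}\leq5$. The lower bound follows from \eqref{eq:lower}, \eqref{eq:elementary} and
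\[
a\prod_{i=1}^{m-1}\min(1,ia)\geq\frac{(m-1)!}{(5m)^m}\geq\frac1{m(5e)^m}.
\]

For the upper bound, note that $N_i\in\{1,2\}$ for $i<m$. The value $2$ occurs $\lfloor(m-1)a\rfloor\leq m/w$ times. If $N_i=2$, then $1-\lambda_i^{-1}\leq\rho_i$ by \eqref{eq:drift}, and so $\mu_i\leq\nu_i\lambda_i^2\leq4w^2\nu_i$. If $N_i=1$, then $\rho_i=\rho_{i-1}-a$ and $\lambda_i=\rho_{i-1}/a$, and so
\[
\mu_i\leq\frac{\rho_i}{\rho_{i-1}}=\frac{\nu_i}{\rho_{i-1}(1-\rho_i)}.
\]
During $l$ consecutive steps with $N_i=1$ the drift decreases by $a$ each time and stays in $(0,1]$. Over these steps each of the products $\prod\rho_{i-1}$ and $\prod(1-\rho_i)$ is therefore at least $l!\,a^l\geq e^{-w}$. There are at most $m/w+1$ maximal stretches of such steps. Hence
\[
\prod_{i=1}^{m-1}\frac{\mu_i}{\nu_i}\leq(4w^2)^{m/w}e^{2m+2w}\leq e^{16m}.
\]
Now apply Proposition~\ref{pr:construction} and \eqref{eq:elementary}, using $(1+w)w\leq30m^2$.

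\item $w>4m+1$. Here $(3/4)^mw^{1/m}\leq\Delta_{m,n}(w)\leq w^{1/m}$. The upper bound follows from \eqref{eq:regular bound}. By Lemma~\ref{lem:large}, $G\geq2^{1/m}$ and $G\geq w^{1/m}/3$. Thus $G-1\geq(1-2^{-1/m})G\geq w^{1/m}/(6m)$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diagonal}]
By Theorem~\ref{th:main} and Lemma~\ref{lem:zeros}, the matrix exists exactly when $\Delta_{m,n}(w_0)=0$. For a reduced fraction $w_0=u/v$, the factor $\langle i/w\rangle$ vanishes at $w_0$ exactly when $u$ divides $i$, and it then vanishes to first order. There are $\lfloor(m-1)/u\rfloor$ such factors. If $w_0=m/n$, this number is $\gcd(m,n)-1$, and the factor $nw-m$ vanishes too.
\end{proof}

\section{Proof of Theorem \ref{th:small}}

\begin{proof}[Proof of Theorem \ref{th:small}]
Again we may assume that $\Delta_{m,n}(w)>0$. The upper bound in the formula follows from Proposition~\ref{pr:construction} and \eqref{eq:mu small}. Since every $\lambda_i$ is less than $2$, we also have $\mu_i\leq1/2$ and $\lambda_m-1\leq1$. This gives the last assertion.

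For $w\geq1/2$ the lower bound follows from \eqref{eq:lower} and \eqref{eq:elementary}. Let $w<1/2$, and let $\xi$ be totally irrational with $\omega(\xi)=w$. By \eqref{eq:K} and $\Lambda(t)\leq t/(2-2t)$, Corollary~\ref{cor:linear} applies with
\[
\beta=w^2,\qquad\kappa=\frac{a(a+3)}{2(1-w-w^2)}.
\]
For this choice $2+\kappa/\nu_i=e^{O(w)}/(2w^2\nu_i)$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\Pi_{m-1}\geq\frac{1-w}{1+3w}\,w\vartheta .
\end{equation}

We may assume that $\Pi_{m-1}<w$. If $m\geq2$, then $\Pi_{m-2}\leq w/(4\kappa)\leq\beta$. So in all cases $S_{m-1}\leq\Pi_{m-1}$. The numbers $t_i=aB_i/(1-B_i)$, $0\leq i<m$, therefore have a sum
\[
t\leq\frac{a\Pi_{m-1}}{1-w}.
\]
If $t\geq1$, then \eqref{eq:goal} follows. Suppose that $t<1$. The function $\Lambda$ is convex and vanishes at $0$, so it is superadditive. Theorem~\ref{th:recursive} and \eqref{eq:K} give
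\[
a\Lambda(\vartheta)=n-ma\leq(a+3)\sum_i\Lambda(t_i)\leq(a+3)\Lambda(t).
\]
By convexity again, $t\geq\vartheta/(1+3w)$. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{th:square}}

\begin{proof}[Proof of Theorem \ref{th:square}]
Put $n=km$, $\varepsilon=k-a$ and $\kappa_0=k(k+1)/2$. As $\varepsilon\to0^+$,
\[
\rho_i=i\varepsilon,\quad\nu_i\sim i\varepsilon\quad(1\leq i<m),\qquad n-ma=m\varepsilon,\qquad
\frac\varepsilon{\kappa_0}\sim\frac{2(kw-1)}{k+1}.
\]

With $t=a(Q-1)$, the inequality $Q^r\geq1+rt/a$ gives
\[
K(Q)\leq t\sum_{r\geq0}\Bigl(1-\frac{r(1-t)}a\Bigr)^+ .
\]
The sum tends to $(k+1)/2$ as $t\to0$ and $a\to k$. Hence Corollary~\ref{cor:linear} applies with $\beta=\sqrt\varepsilon$ and $\kappa=\kappa_0+o(1)$. Inequality \eqref{eq:linear} yields
\[
G_{m,n}(w)-1\geq(1+o(1))\,m!\,(\varepsilon/\kappa_0)^m .
\]

In the construction, the first step has $N_1=k$ and $\rho=1$, and all later steps have $N_i=k+1$. In either case \eqref{eq:drift} gives
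\[
i\varepsilon\geq\sum_{r=1}^k(1-\lambda_i^{-r})\qquad(1\leq i\leq m).
\]
Thus $\lambda_i-1\leq(1+o(1))\,i\varepsilon/\kappa_0$. Since $\mu_i\leq\lambda_i-1$, Proposition~\ref{pr:construction} gives the matching upper bound.
\end{proof}

We have not determined the exact value of $G_{m,n}(w)$ for $m,n\geq2$ when $\Delta_{m,n}(w)>0$. The two explicit bounds can be fairly close, however. For $(m,n)=(2,3)$ and $w\to2/3$, Theorem~\ref{th:recursive} and Proposition~\ref{pr:construction} place all limit values of $(G_{2,3}(w)-1)/(3-2/w)$ between $0.05$ and $0.066$. The regular graph gives $2/15$.

\section*{AI assistance}

This paper was written by an AI model. Its proofs have not been independently checked.

\end{document}
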